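# Most visited sites and the cover time of critical branching random walk in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider simple random walk indexed by a critical Galton–Watson tree with $n$ vertices and offspring variance $\sigma^2$. We prove that on $\mathbb Z^4$ its most visited site receives $(\sigma^2/\pi^2+o(1))\log^2 n$ visits. We also find the number of thick points at every level, which proves a conjecture of Berestycki, Hutchcroft and Jego. We show that the threshold for covering the torus $(\mathbb Z/N\mathbb Z)^4$ is $n=(16\sigma^2/\pi^2)N^4\log^2N$. Finally, the unconditioned walk visits its starting point at least $n$ times with probability $\exp(-(\pi\sqrt2/\sigma+o(1))\sqrt n)$.

## 1. Introduction

Let $\mu$ be an offspring law with mean $1$, variance $\sigma^2>0$ and a finite exponential moment. Let $\theta$ be a symmetric, finitely supported step law that generates $\mathbb Z^4$ and has covariance $Q$. Put
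$$\|x\|=\tfrac12\sqrt{x\cdot Q^{-1}x},\qquad \gamma=\frac1{8\pi^2\sqrt{\det Q}},\qquad \kappa=2\sigma^2\gamma .$$
For simple random walk, $\|\cdot\|$ is the Euclidean norm and $\kappa=4\sigma^2/\pi^2$. Write $\langle x\rangle=\max(1,\|x\|)$. Let $B(x,r)$ be the closed lattice ball and $B(r)=B(0,r)$.

Let $\mathcal T$ be a $\mu$-Galton–Watson tree with height $H$, and let $\mathcal T_v$ be the subtree formed by $v$ and its descendants. Under $\mathbb P_z$, $(S_v)_{v\in\mathcal T}$ is the branching random walk (BRW) started at $z$. Its local time is $L(x)=\#\{v:S_v=x\}$.

The tree *killed outside $D$*, denoted $\mathcal T^D$, consists of the vertices that lie in $D$ together with all their ancestors. We write $L_R$ for the local time of $\mathcal T^{B(R)}$. We write $\mathbb P^n=\mathbb P_0(\,\cdot\mid|\mathcal T|=n)$, for those $n$ for which this is defined.

### Previous results

Dimension four is to BRW what dimension two is to random walk. For planar random walk, Dembo, Peres, Rosen and Zeitouni proved the Erdős–Taylor conjecture on the most visited site [7] and Aldous's conjecture on the cover time [8]. To our knowledge, the best results on the corresponding questions for BRW are the following.

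* **Typical behaviour.** Zhu [15, Theorem 1.1] proved that
$$\mathbb P_z(L(0)>0)\sim\frac{\gamma}{\kappa\|z\|^2\log\|z\|}.\tag{1.1}$$
The asymptotic size of the range was found in [12, 15]. Chen and Lin [5] showed that, given $L(0)>0$, the variable $L(0)/(\kappa\log\|z\|)$ is asymptotically exponential. The continuum version is due to Le Gall and Merle [13].
* **Tails.** Angel, Hutchcroft and Járai [2] proved $\mathbb P_0(L(0)\ge n)=\exp(-\Theta(\sqrt n))$. Asselah and Schapira [3] extended this to balls. Neither work identifies the constant.
* **Thick points.** Berestycki, Hutchcroft and Jego [4] found exact exponents for the number of first entrances of branching Brownian motion into balls. For the local time of the lattice walk, they proved the lower bound on the number of $a$-thick points for all $a<4$. Their upper bound matches it only for $a$ below a threshold $a_0$. They conjecture that the lower bound is also sharp for $a\in[a_0,4)$ [4, §1.6].
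* **Cover time.** Zhu [16] found the covering threshold of the torus in dimensions $d\ge5$, where it has order $N^d\log N$.

### New results

**Theorem 1 (most visited site and thick points).** Start the BRW at $0$, let $R\to\infty$, and condition on any one of the following events:

(a) $|\mathcal T|=n$, where $R=n^{1/4}$;

(b) $H\ge R^2$;

(c) $S(\mathcal T)\not\subset B(R)$.

Then, in probability,
$$\frac{\max_xL(x)}{\log^2R}\to4\kappa,\qquad 
\frac{\log\#\{x:L(x)\ge a\kappa\log^2R\}}{\log R}\to4-a\quad(0<a<4).$$
In cases (b) and (c) the same holds for $L_R$.

**Theorem 2 (cover time and late points).** Let $U$ be the number of points of $(\mathbb Z/N\mathbb Z)^4$ not visited by the projected BRW under $\mathbb P^n$, where $n=n(N)$. Put $u_N=n/(\kappa N^4\log^2N)$.

1. If $\liminf u_N>4$, then $\mathbb P^n(U=0)\to1$.
2. If $\limsup u_N<4$, then $\mathbb P^n(U=0)\to0$.
3. If $u_N\to u\in(0,4)$, then $\log U/\log N\to4-u$ in probability.

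**Theorem 3 (tail of the local time).** If $\log\langle z_n\rangle/\sqrt n\to\tau\in[0,\infty)$, then
$$-\frac1{\sqrt n}\log\mathbb P_{z_n}(L(0)\ge n)\to I(\tau):=\inf_{u>\tau}\Big(2u+\frac1{\kappa u}\Big).$$
In particular, $\mathbb P_0(L(0)\ge n)=\exp(-(1+o(1))\sqrt{8n/\kappa})$.

In the setting of [4], the lower bounds in Theorem 1 were known. We give a different proof that covers general $\mu$ and $\theta$ and conditioning on the exact size. The upper bounds for all $a$, the resulting limit for the maximum, and Theorems 2 and 3 are new.

### Method

Zhu proves (1.1) by writing the hitting probability as the Green function of a single random walk, killed by its side branches at a rate of order $\|z\|^{-2}/\log\|z\|$. This potential is invisible over a few scales. Over many scales its effect is deterministic and is governed by the logarithmically divergent sum of the squared Green function.

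A similar picture holds for potentials of either sign. Tilting the BRW by $\exp(\lambda L(x)/(\kappa t))$, where $t=\log R$, produces an equally weak potential. The Laplace transform minus one then behaves like the Green function times a slowly varying "charge" $\varphi$. On the logarithmic scale the charge obeys $\varphi'=\varphi^2$, and (1.1) corresponds to the solution $\varphi(s)=-1/s$. Proposition 3.2 turns this into an upper bound for signed charges at one or two points. Positive charges give Theorems 1 and 3, and negative charges give Theorem 2.

Semilinear equations were used for related questions in [6, 4], and high moments in [2]. The optimisation over the radius in Theorem 3 follows the strategy described in [4]. Our truncated second moments follow [7, 8], with finitely many scales as in [10].

Constants may depend on $\mu$, $\theta$ and any fixed parameters. Error terms are uniform in the lattice points involved. "W.h.p." means with probability tending to one.

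## 2. Standard estimates

Let $P$ be the transition operator of the $\theta$-walk and $g$ its Green function. Write $Gq=g*q$, so that $(I-P)Gq=q$. By [11, Theorem 4.3.1],
$$g(x)=\gamma\|x\|^{-2}+O(\|x\|^{-4}),\qquad g(x)\asymp\langle x\rangle^{-2}.\tag{2.1}$$
The unit ball of $\|\cdot\|$ has volume $1/\gamma$. Comparison with an integral therefore gives
$$\frac{\sigma^2}2\sum_{y\in B(e^u)}g(y)^2=\kappa u+O(1),\qquad u\ge0.\tag{2.2}$$

**Lemma 2.1.** Uniformly over functions $\psi$ with $|\psi|\le1$,
$$G(g^2\psi)(z)=g(z)\Big(\sum_{\|y\|\le\|z\|}g(y)^2\psi(y)+O(1)\Big).$$

*Proof.* For $\|y\|\le\|z\|/2$, (2.1) gives $|g(z-y)-g(z)|\le C\langle y\rangle\langle z\rangle^{-3}$. Summing this against $g(y)^2$ gives $O(g(z))$. Moreover $\sum_{\|y\|>\|z\|/2}g(z-y)g(y)^2=O(g(z))$ and $\sum_{\|z\|/2<\|y\|\le\|z\|}g(y)^2=O(1)$. ∎

We identify the torus with the cube $\Lambda_N=\mathbb Z^4\cap[-N/2,N/2)^4$.

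**Lemma 2.2.** There is a function $\Gamma$ on the torus with $(I-P)\Gamma=\delta_0-N^{-4}$ and $\Gamma=g+O(N^{-2})$ on $\Lambda_N$.

*Proof.* Let $\chi$ be smooth, equal to $1$ near $0$, and supported in $(-\frac14,\frac14)^4$. Put $\Gamma_0=g\,\chi(\cdot/N)$. The function $e=(I-P)\Gamma_0-\delta_0+N^{-4}$ has mean zero. It is $O(N^{-4})$ by (2.1) and the symmetry of $\theta$. The lazy walk $\tilde P=(I+P)/2$ on the torus has total variation mixing time $O(N^2)$. Hence $\Gamma=\Gamma_0-\frac12\sum_{j\ge0}\tilde P^je$ has the required properties. ∎

Let $\pi_j(m)$ be the probability that $j$ independent trees have $m$ vertices in total. The Otter–Dwass formula reads $\pi_j(m)=\frac jm\mu^{*m}(m-j)$. The non-uniform local limit theorem [14, Ch. VII] gives $\mu^{*m}(m-j)\le Cm^{-1/2}(1+j/\sqrt m)^{-3}$. Therefore
$$\pi_j(m)\le C\min\{jm^{-3/2},\,m^{-1},\,j^{-2}\}.\tag{2.3}$$
We also use the classical estimates
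$$\mathbb P(|\mathcal T|=n)\asymp n^{-3/2},\qquad\mathbb P(|\mathcal T|\ge m)\le Cm^{-1/2},\qquad\mathbb P(H\ge h)\asymp h^{-1},\tag{2.4}$$
and the height bound of [1],
$$\mathbb P^n(H\ge h)\le Ce^{-ch^2/n}.\tag{2.5}$$

Fix a tree $\mathbf t$ with $m$ vertices. By the cycle lemma (see [9]), the $\mathbb P^n$-expected number of $v$ with $\mathcal T_v=\mathbf t$ is $n\,\mathbb P(\mathcal T=\mathbf t)\,\mu^{*(n-m)}(n-m)/\mu^{*n}(n-1)$. For $m\le n/2$ this is at most $Cn\,\mathbb P(\mathcal T=\mathbf t)$. At most $H+1$ vertices have $|\mathcal T_v|>n/2$. Hence
$$\mathbb E^n\#\{v:\mathcal T_v\text{ has height}\ge h\}\le Cn/h+C\sqrt n.\tag{2.6}$$

Apply (2.5) with $h=m^{1/2+\varepsilon}$, and then Hoeffding's inequality along each ancestral line. For each $\varepsilon>0$ this gives a $c>0$ such that, for large $m$,
$$\mathbb P_0\big(|\mathcal T|\le m,\ S(\mathcal T)\not\subset B(m^{1/4+\varepsilon})\big)\le e^{-m^c}.\tag{2.7}$$
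It follows that
$$cR^{-2}\le\mathbb P_0(S(\mathcal T)\not\subset B(R))\le R^{-2+o(1)}.\tag{2.8}$$
The upper bound comes from (2.4) and (2.7). For the lower bound, apply the central limit theorem to one line of length $R^2$.

## 3. Laplace transforms

**Lemma 3.1.** There are $c_0\in(0,1)$ and $C_0$, depending only on $\mu$, with the following property. Let $D$ be a subset of $\mathbb Z^4$ or of a torus. Suppose that $|h|,|w|\le c_0$, that $w\ge0$ off $D$, and that on $D$
$$(I-P)w\ge h+\tfrac{\sigma^2}2(Pw)^2+C_0\big(h^2+|h||Pw|+|Pw|^3\big).\tag{3.1}$$
Then $\mathbb E_z\exp\big(\sum_{v\in\mathcal T^D}h(S_v)\big)\le1+w(z)$ for $z\in D$.

*Proof.* The generating function $f$ of $\mu$ satisfies $f(1+y)=1+y+\sigma^2y^2/2+O(|y|^3)$ near $y=0$. So (3.1) implies $e^hf(1+Pw)\le1+w$ on $D$. Since $w1_D\le w$, the process
$$\exp\Big(\sum_{v\in\mathcal T^D,\,|v|<j}h(S_v)\Big)\prod_{v\in\mathcal T^D,\,|v|=j}(1+w(S_v)),\qquad j\ge0,$$
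is a nonnegative supermartingale. The tree is almost surely finite, so Fatou's lemma gives the claim. ∎

Fix $k\in\{1,2\}$, $0<\beta<1\le b$ and $\lambda,\nu\in\mathbb R$. Put $k_s=1$ for $s<\beta$ and $k_s=k$ for $s\ge\beta$. Call these parameters *admissible* if the equation
$$\varphi(s)=\lambda+\nu1_{\{s\ge\beta\}}+\int_0^sk_u\,\varphi(u)^2\,du\tag{3.2}$$
has a bounded solution on $[0,b]$. Explicitly,
$$\varphi(s)=\frac\lambda{1-\lambda s}\ \ (s<\beta),\qquad
\varphi(\beta)=\frac{\lambda}{1-\lambda\beta}+\nu,\qquad
\varphi(s)=\frac{\varphi(\beta)}{1-k(s-\beta)\varphi(\beta)}\ \ (s\ge\beta).$$

For large $t$, put $R=e^{bt}$ and $r=e^{\beta t}$. Let $\ell_r(x)$ be the average of $L_R$ over $B(x,r)$. Let $X\subset B(R/2)$ consist of $k$ points, at distance at least $rt$ from each other if $k=2$. Define
$$F=\frac1{\kappa t}\sum_{x\in X}\big(\lambda L_R(x)+\nu\ell_r(x)\big).$$
Finally, let $\partial B(\rho)=\{z:\rho-d_\theta\le\|z\|\le\rho\}$, where $d_\theta$ is the largest step length.

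**Proposition 3.2.** For admissible parameters and $t\to\infty$, the following hold.

(i) For $z\in B(R)$, we have $\mathbb E_ze^F\le1+\frac Ct\sum_{x\in X}g(z-x)$.

(ii) If $b>1$, $X\subset B(e^t/t)$ and $z\in\partial B(e^t)$, then
$$\mathbb E_ze^F\le1+\big(k\varphi(1)+o(1)\big)\frac{\gamma e^{-2t}}{\kappa t}.$$

*Proof.* We construct a function $w$ satisfying (3.1).

*Step 1: the source.* Fix a small $\varepsilon>0$. Let $\varphi_\varepsilon$ solve (3.2) with the integrand replaced by $k_u\varphi_\varepsilon(u)^2+\varepsilon$. By continuous dependence, $\varphi_\varepsilon$ exists on $[0,b+\varepsilon]$, and it tends to $\varphi$ uniformly on $[0,b]$ as $\varepsilon\to0$.

Write $s(z)=t^{-1}\log\langle z\rangle$ and let $m_r$ be the uniform probability on $B(r)$. Set
$$\mathcal Z=\{0\}\cup\{r/t\le\|z\|\le rt\}\cup\{R/t\le\|z\|\le2R\},\qquad h_0=\frac{\lambda\delta_0+\nu m_r}{\kappa t},$$
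$$\zeta(z)=\frac{\sigma^2}2\Big(\frac{g(z)}{\kappa t}\Big)^2\Big(k_{s(z)}\varphi_\varepsilon(s(z))^2+\varepsilon+\sqrt t\,1_{\mathcal Z}(z)\Big)1_{B(2R)}(z),$$
$$q=h_0+t^{-1/2}|h_0|+\zeta .$$

By (2.2), $\sqrt t\sum_{\mathcal Z}g^2=O(\sqrt t\log t)=o(t)$. Lemma 2.1, (2.2) and summation by parts then give
$$G\zeta(z)=\frac{g(z)}{\kappa t}\Big(\int_0^{s(z)\wedge b}\big(k_u\varphi_\varepsilon(u)^2+\varepsilon\big)\,du+o(1)\Big).$$
By (2.1), $Gm_r\le Cg$ everywhere. Also $Gm_r=o(g)$ for $\|z\|<r/t$, and $Gm_r=(1+o(1))g$ for $\|z\|>rt$. Hence $|Gq|\le Cg/t$ everywhere, and
$$Gq(z)=\frac{g(z)}{\kappa t}\big(\varphi_\varepsilon(s(z)\wedge b)+o(1)\big)\tag{3.3}$$
outside the annulus $r/t\le\|z\|\le rt$. If $\nu=0$, then (3.3) holds for all $z$. In the same way,
$$\sum_zq(z)=\frac{\varphi_\varepsilon(b)+o(1)}{\kappa t},\qquad\sum_z|q(z)|=O(1/t).\tag{3.4}$$

*Step 2: the source dominates the nonlinearity.* Let $W$ be any function with $W=Gq+O(R^{-2}/t)$ on $B(3R)$. We have $PGq=Gq-q$, with $q(0)=O(1/t)$ and $q=o(g/t)$ off the origin. So $PW=O(g/t)$ on $B(2R)$, and
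$$PW(z)=\frac{g(z)}{\kappa t}\big(\varphi_\varepsilon(s(z))+o(1)\big)\quad\text{on }B(2R)\setminus\mathcal Z.$$
On $\mathcal Z$ we use the term $\sqrt t$ in $\zeta$. For large $t$ and all $z\in B(2R)$, we obtain
$$\zeta(z)\ge\frac{\sigma^2}2k_{s(z)}\big(PW(z)\big)^2+\frac{\sigma^2\varepsilon}4\Big(\frac{g(z)}{\kappa t}\Big)^2.\tag{3.5}$$

*Step 3: verification.* Take $W=Gq+AR^{-2}/t$, with the constant $A$ so large that $W(z)\ge0$ for $\|z\|\ge R/2$. Put
$$w=\sum_{x\in X}W(\cdot-x),\qquad h=\sum_{x\in X}h_0(\cdot-x),\qquad D=B(R).$$
Both $w$ and $h$ are $O(1/t)$, and $w\ge0$ off $D$. We claim that for $z\in D$,
$$(Pw(z))^2\le\sum_{x\in X}\Big[k_{s(z-x)}\big(PW(z-x)\big)^2+o(t^{-2})\,g(z-x)^2\Big].\tag{3.6}$$
For $k=1$ this is trivial. Let $X=\{x,y\}$. If $z$ is at distance at least $r$ from both points, use $(\alpha_1+\alpha_2)^2\le2\alpha_1^2+2\alpha_2^2$. If instead $\|z-x\|<r$, say, then $g(z-y)=O(t^{-2})g(z-x)$. Thus $PW(z-y)=o(g(z-x)/t)$, and (3.6) follows.

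Now $(I-P)w=\sum_xq(\cdot-x)$. By (3.5) and (3.6), the terms $\zeta(\cdot-x)$ dominate $\frac{\sigma^2}2(Pw)^2+C_0|Pw|^3$. The terms $t^{-1/2}|h_0(\cdot-x)|$ dominate $C_0(h^2+|h||Pw|)=O(|h|/t)$. So (3.1) holds, and $\mathbb E_ze^F\le1+w(z)$.

This gives (i). For (ii), use (3.3) and let $\varepsilon\to0$. ∎

**Proposition 3.3.** Fix $\eta\in(0,1)$ and put $\omega=(1-\eta)/(\kappa N^4\log N)$. For large $N$ and all $x,z$, the BRW on the torus satisfies
$$\mathbb E_z\big[e^{\omega|\mathcal T|};\,L(x)=0\big]\le1.$$

*Proof.* We may take $x=0$. Use the construction above with $k=b=1$, $\nu=0$ and $R=cN$, where $c$ is so small that $B(6R)\subset\Lambda_N$. Choose $\lambda$ very negative and then $\varepsilon$ small, so that $\varphi_\varepsilon<-(1-\eta/2)$ on $[0,1]$. By (3.3), $Gq<0$ everywhere.

By Lemma 2.2 and (3.4), $\Gamma*q=Gq+O(N^{-2}/t)$ on $\Lambda_N$. Here we also use that if $z\in\Lambda_N$, $y\in B(2R)$ and $z-y\notin\Lambda_N$, then both $\Gamma(z-y)$ and $g(z-y)$ are $O(N^{-2})$. So $W=\Gamma*q-AN^{-2}/t$ is nonpositive for a large constant $A$. It satisfies
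$$(I-P)W=q+\omega',\qquad\text{where}\quad\omega'=-N^{-4}\sum_z q(z)\ge\omega+c'N^{-4}/t$$
for some $c'>0$.

We check (3.1) on the whole torus with $w=W$ and $h=h_0+\omega$. On $B(2R)$, the terms $(PW)^2$ and $|PW|^3$ are handled by (3.5). Off $B(2R)$ they are $O(N^{-4}t^{-2})=o(\omega'-\omega)$. The remaining errors are $O(|h_0|/t)+O(N^{-4}t^{-2})$, and these are absorbed by $t^{-1/2}|h_0|$ and $\omega'-\omega$.

Lemma 3.1 now gives $\mathbb E_z\exp(\omega|\mathcal T|+\lambda L(0)/(\kappa t))\le1$, which implies the claim. ∎

## 4. The tail of the local time

In this section $R=e^t$ and $R'=R/t$. Apply Proposition 3.2(i) with $k=b=1$, $\nu=0$ and $\lambda\in(0,1)$. For $x\in B(R/2)$ and $z\in B(R)$, it gives
$$0\le\mathbb E_ze^{\lambda L_R(x)/(\kappa t)}-1\le Cg(z-x)/t.\tag{4.1}$$
By Markov's inequality, for fixed $a>0$,
$$\mathbb P_z(L_R(x)\ge a\kappa t^2)\le Cg(z-x)R^{-\lambda a}.\tag{4.2}$$

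**Lemma 4.1.** Fix $a>0$. Uniformly in $x,z\in B(2R')$ with $\|z-x\|\ge R'$,
$$\mathbb P_z(L_R(x)\ge a\kappa t^2)=R^{-2-a+o(1)}.$$

*Proof.* The upper bound follows from (4.2). For the lower bound, put $Y=L_R(x)/(\kappa t^2)$. We first show that
$$\mathbb E_zY^{\lceil at\rceil}\ge R^{-2+a\log a-a-o(1)}.\tag{4.3}$$

*A recursion for the moments.* Let $M_p(y)=\mathbb E_y\binom{L_R(x)}p$ and $V_p=PM_p$. Count only those $p$-sets that lie in the subtrees of one or two children of the root. On $B(R)$ this gives
$$M_p\ge PM_p+\frac{\sigma^2}2\sum_{i=1}^{p-1}V_iV_{p-i}.$$
Let $G_R$ be the Green function killed outside $B(R)$. Iterating the last inequality, we get for $y\in B(R)$
$$M_p(y)\ge V_p(y)\ge\frac{\sigma^2}2\sum_{y'\ne y}G_R(y,y')\sum_{i=1}^{p-1}V_i(y')V_{p-i}(y').\tag{4.4}$$
Also $V_1(y)=G_R(y,x)$ for $y\ne x$. Fix a small $\eta>0$. For large $t$ and $y,y'\in B(6R')$,
$$G_R(y,y')\ge g(y-y')-CR^{-2}\ge(1-\eta)g(y-y').$$

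Let $A_j=\{y':e^{\eta j}\le\|y'-x\|<e^{\eta(j+1)}\}$. There is $j_0=j_0(\eta)$ such that, for $j\ge j_0$ and $\|y-x\|\ge e^{\eta(j+1)}$,
$$\frac{\sigma^2}2\sum_{y'\in A_j}\frac{g(y-y')}{g(y-x)}\,g(y'-x)^2\ge(1-\eta)\kappa\eta.\tag{4.5}$$
To see this, let $j\to\infty$ and pass to a subsequence along which $e^{-\eta j}(y-x)$ converges, possibly to infinity. By (2.1) and Fatou's lemma, the lower limit of the left side is at least the corresponding integral. That integral equals $\kappa\eta$, by the mean value property of $\|\cdot\|^{-2}$ on $\|\cdot\|$-spheres.

Write $(m)_i$ for the falling factorial. We claim that for all integers $p\ge1$ and $m\ge0$, and all $y$ with $e^{\eta(j_0+m)}\le\|y-x\|\le4R'$,
$$V_p(y)\ge(1-\eta)\,g(y-x)\,\big((1-\eta)^3\kappa\eta\big)^{p-1}(m)_{p-1}.\tag{4.6}$$
The case $p=1$ is clear. For the induction on $p$, restrict (4.4) to the shells $A_{j_0+l}$ with $0\le l<m$. Then apply (4.5) and
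$$\sum_{l<m}\sum_{i=1}^{p-1}(l)_{i-1}(l)_{p-i-1}\ge(p-1)\sum_{l<m}(l)_{p-2}=(m)_{p-1}.$$
This proves (4.6).

Now take $p=\lceil at\rceil$, $y=z$ and $m=\lfloor\eta^{-1}\log R'\rfloor-j_0$. We have $(m)_{p-1}\ge(m-p)^{p-1}$ and $\eta(m-p)=(1-a\eta-o(1))t$. Therefore
$$\mathbb E_zY^p\ge R^{-2-o(1)}\,p!\,t^{-p}\big((1-\eta)^3(1-a\eta)\big)^p.$$
Stirling's formula and $\eta\to0$ give (4.3).

*From moments to probabilities.* Keep $p=\lceil at\rceil$, fix $\eta\in(0,a)$, and take $\lambda<1$ close to $1$. For $\lambda t\ge1$ and $y>0$ we have $y/(e^{\lambda ty}-1)\le(1+y)e^{-\lambda ty}$. So (4.1) gives
$$\mathbb E_z[Y^p;|Y-a|\ge\eta]\le R^{-2+o(1)}\sup_{y>0,\,|y-a|\ge\eta}(y^{p-1}+y^p)e^{-\lambda ty}.$$
Both terms are unimodal, with mode in $(a-\eta,a+\eta)$. So the supremum is attained at $y=a\pm\eta$.

The function $a\log y-y$ has its unique maximum at $y=a$. Hence, for $\lambda$ close enough to $1$, the last display is negligible compared with (4.3). It follows that
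$$\mathbb P_z(|Y-a|<\eta)\ge\tfrac12(a+\eta)^{-p}\,\mathbb E_zY^p\ge R^{-2-a-\eta-o(1)}.$$
Replace $a$ by $a+\eta$ and let $\eta\to0$. ∎

The next lemma uses a path representation resembling Zhu's, with the side branches creating mass instead of killing it.

**Lemma 4.2.** For $\lambda\in(0,1)$ and $z\in B(R)$,
$$\mathbb E_z\big[|\mathcal T^{B(R)}|\,e^{\lambda L_R(0)/(\kappa t)}\big]\le R^{2+o(1)}.$$

*Proof.* Let $F=\lambda L_R(0)/(\kappa t)$ and $w(z)=\mathbb E_ze^F-1$. Let $U_j(z)$ be the expectation of $e^F$ times the size of generation $j$ of $\mathcal T^{B(R)}$. Decomposing at the root gives
$$U_0=(1+w)1_{B(R)},\qquad U_{j+1}=1_{B(R)}\,e^{\lambda\delta_0/(\kappa t)}f'(1+Pw)\,PU_j.$$
By (4.1), $U_j\le2\mathsf K^j1_{B(R)}$, where $\mathsf K=1_{B(R)}(1+Cg/t)P$.

Fix $\alpha\in(0,1)$ and put $\Psi(z)=(A+\|z\|^2)^{-\alpha}$. In coordinates in which $\|\cdot\|$ is Euclidean, the steps have covariance $I/4$, and
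$$\Delta\Psi\le-4\alpha(1-\alpha)(A+\|z\|^2)^{-\alpha-1}.$$
The third derivatives of $\Psi$ are $O((A+\|z\|^2)^{-\alpha-3/2})$. For a large fixed $A$, Taylor's formula therefore gives $(I-P)\Psi\ge c\langle z\rangle^{-2}\Psi$.

For large $t$ it follows that $\Psi\ge\mathsf K\Psi+c'R^{-2-2\alpha}1_{B(R)}$. Iteration yields $\sum_j\mathsf K^j1_{B(R)}\le CR^{2+2\alpha}$. Let $\alpha\to0$. ∎

**Proof of Theorem 3.** *Lower bound.* Fix $u>\tau$ and $\eta>0$. Put $t=u\sqrt n$ and $a=1/(\kappa u^2)$, so that $n=a\kappa t^2$ and $\|z_n\|=o(R')$.

Let $Z$ count the particles of generation $\lfloor R'^2\rfloor$ that lie in $\{R'\le\|y\|\le2R'\}$. Then $\mathbb EZ\ge c$ by the central limit theorem, and $\mathbb EZ^2\le1+\sigma^2R'^2$. By Lemma 4.1, each of these particles independently produces at least $n$ visits to $0$ with probability at least $p_*=R^{-2-a-\eta}$. Hence
$$\mathbb P_{z_n}(L(0)\ge n)\ge p_*\mathbb EZ-p_*^2\,\mathbb EZ^2\ge cp_*/2.$$
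Since $(2+a)t=(2u+1/(\kappa u))\sqrt n$, this gives the lower bound.

*Upper bound.* Fix $\varepsilon>0$ and $\lambda\in(0,1)$. For $i\ge1$ put
$$u_i=\tau+i\varepsilon,\qquad m_i=e^{4u_i\sqrt n},\qquad R_i=e^{u_{i+1}\sqrt n}.$$
Choose $i_*$ with $2u_{i_*}>I(\tau)$. By (2.4), the event $|\mathcal T|>m_{i_*}$ is negligible. By (2.7), on the event $|\mathcal T|\le m_i$ we may assume that the walk stays in $B(R_i)$.

By (4.2), the event $\{L(0)\ge n,\ |\mathcal T|\le m_1\}$ then contributes at most
$$\exp\Big(-\sqrt n\Big(2\tau+\frac\lambda{\kappa u_2}-o(1)\Big)\Big).$$
For $2\le i\le i_*$, Lemma 4.2 bounds the contribution of $m_{i-1}<|\mathcal T|\le m_i$ by
$$m_{i-1}^{-1}R_i^{2+o(1)}e^{-\lambda\sqrt n/(\kappa u_{i+1})}=\exp\Big(-\sqrt n\Big(2u_{i+1}+\frac\lambda{\kappa u_{i+1}}-8\varepsilon-o(1)\Big)\Big).$$
Each of these finitely many rates is at least $\lambda I(\tau)-8\varepsilon$. Let $\varepsilon\to0$ and $\lambda\to1$. ∎

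## 5. Conditioning on the size

The following lemma passes from independent forests to $\mathbb P^n$. It holds on $\mathbb Z^4$ and on tori.

**Lemma 5.1.** Fix $\delta\in(0,\frac14)$ and put $J_0=\sqrt n/\log n$. Let $\mathcal E_n$ be a set of spatial forests. Suppose that any $j\ge J_0/2$ independent BRWs, with arbitrary starting points, form a forest in $\mathcal E_n$ with probability at most $\epsilon_n=o(\log^{-4}n)$.

Then, w.h.p. under $\mathbb P^n$, there are at least $J_0/2$ disjoint subtrees $\mathcal T_v$ that have total size at least $(1-2\delta)n$ and form a forest not in $\mathcal E_n$.

*Proof.* Under $\mathbb P_0$, explore the first $m=\lfloor\delta n\rfloor$ vertices in depth-first order, revealing their children and the children's positions. Let $J$ be the number of revealed but unexplored vertices. Then $\mathbb P(J\ge1)\le Cn^{-1/2}$. Given the exploration, the subtrees of these $J$ vertices are independent BRWs. By (2.3),
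$$\mathbb P(J<J_0,\ |\mathcal T|=n)\le Cn^{-1/2}J_0n^{-3/2}=o(n^{-3/2}).$$

If $J\ge J_0$, discard the first $J_1=\lfloor\sqrt n/\log^2n\rfloor$ subtrees and keep the others. By exchangeability, the $\mathbb P^n$-expected size of the discarded part is at most $nJ_1/J_0=o(n)$. So w.h.p. the kept forest has size at least $(1-2\delta)n$.

Condition on the exploration and on the kept forest. The event $|\mathcal T|=n$ then prescribes the total size of the discarded trees, so by (2.3) it has conditional probability at most $CJ_1^{-2}$. Hence
$$\mathbb P(J\ge J_0,\ \text{kept forest}\in\mathcal E_n,\ |\mathcal T|=n)\le Cn^{-1/2}\epsilon_nJ_1^{-2}=o(n^{-3/2}).$$
Dividing by $\mathbb P(|\mathcal T|=n)\asymp n^{-3/2}$ completes the proof. ∎

## 6. Thick points

**Proposition 6.1.** Let $a\in(0,4)$ and $\eta>0$. For large $R=e^t$,
$$\mathbb P_0\big(\#\{x:L_R(x)\ge a\kappa t^2\}\ge R^{4-a-\eta}\big)\ge R^{-2-\eta}.$$

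*Proof.* Fix an integer $K\ge2$ and $\delta\in(0,a/2)$ with $4/K+\delta<\eta$. Put $\mathcal B=\{1/K,\dots,(K-1)/K\}$. Call a point $x$ with $R/t\le\|x\|\le2R/t$ *good* if
$$L_R(x)\ge a\kappa t^2\quad\text{and}\quad\ell_{R^\beta}(x)\le(a+\delta)\kappa(1-\beta)^2t^2\ \text{ for all }\beta\in\mathcal B.$$
Let $Z$ be the number of good points. We use Proposition 3.2(i) with $b=1$.

*First moment.* For $\beta\in\mathcal B$ take
$$k=1,\qquad\lambda=1-\varepsilon,\qquad\nu=\frac{\lambda\varepsilon}{(1-\beta)(1-\lambda\beta)}.$$
Then $\varphi(\beta)<1/(1-\beta)$, so these parameters are admissible. Suppose that $L_R(x)\ge a\kappa t^2$ but the condition at $\beta$ fails. Then
$$F/t\ge\lambda a+\nu(a+\delta)(1-\beta)^2=a+\varepsilon\delta+O(\varepsilon^2).$$
Take $\varepsilon$ small and apply Markov's inequality to $e^F-1\ge0$. This event has probability at most $R^{-2-a-c}$ for some $c>0$. Lemma 4.1 now gives $\mathbb E_0Z=R^{2-a+o(1)}$.

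*Second moment.* Let $\beta\in\mathcal B$ and $tR^\beta\le\|x-y\|<tR^{\beta+1/K}$. Take $X=\{x,y\}$, $\lambda<1$ close to $1$, and $\nu=-\lambda/(2(1-\lambda\beta))$. Then $\varphi(s)=\lambda/(2(1-\lambda s))$ on $[\beta,1]$, so these parameters are admissible. If both points are good, then
$$F/t\ge2\lambda a-(a+\delta)(1-\beta)>0.$$
The negative part of $F$ satisfies $\mathbb E_0F_-\le C\,\mathbb E_0[\ell_r(x)+\ell_r(y)]\le C(g(x)+g(y))$. Therefore
$$\mathbb E_0(e^F-1)_+\le\mathbb E_0(e^F-1)+\mathbb E_0F_-\le R^{-2+o(1)}.$$
Markov's inequality and $\lambda\to1$ give
$$\mathbb P_0(x,y\text{ good})\le R^{-2-a-a\beta+\delta+o(1)}.$$
There are at most $R^{4+4\beta+4/K+o(1)}$ such pairs. By (4.2), the pairs with $\|x-y\|<tR^{1/K}$ contribute at most $R^{2-a+4/K+o(1)}$ in total. Since $a<4$ and $\beta<1$, we obtain
$$\mathbb E_0Z^2\le R^{-2+2(4-a)+4/K+\delta+o(1)}.$$

*Conclusion.* By (2.8), $\mathbb P_0(Z>0)\le R^{-2+o(1)}$. So $\mathbb E_0[Z;Z<R^{4-a-\eta}]\le\frac12\mathbb E_0Z$. The Cauchy–Schwarz inequality gives
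$$\mathbb P_0(Z\ge R^{4-a-\eta})\ge\frac{(\mathbb E_0Z)^2}{4\,\mathbb E_0Z^2}\ge R^{-2-4/K-\delta-o(1)}.\qquad∎$$

**Proof of Theorem 1.** Fix a small $\eta>0$. We prove each bound with $R$ replaced by a radius $R^{1+O(\eta)}$. This suffices, because $\eta$ and $a$ are arbitrary and $4-a$ is continuous in $a$. The upper bounds are proved for all $a>0$, and the case $a>4$ bounds the maximum.

In cases (b) and (c), let $A_R$ be the conditioning event. By (2.4) and (2.8), $\mathbb P_0(A_R)\ge cR^{-2}$.

*Upper bound in cases (b) and (c).* Put $R_1=R^{1+\eta}$ and $t=\log R_1$. By (2.4) and (2.7), the walk stays in $B(R_1/2)$ w.h.p. given $A_R$. By (4.2), the unconditioned expected number of $x\in B(R_1/2)$ with $L_{R_1}(x)\ge a\kappa t^2$ is at most $R_1^{2-a+o(1)}$. Given $A_R$, it is at most $R_1^{4-a+o(1)}$. Now apply Markov's inequality.

*Upper bound in case (a).* Keep $R_1$ and $t$, and put $p=\lceil at\rceil$. The event
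$$\mathcal G=\{H\le n^{3/4},\ S(\mathcal T)\subset B(R_1/2)\}$$
holds w.h.p. under $\mathbb P^n$.

Fix a set of $p$ Ulam–Harris labels. Its *skeleton* consists of these labels and their ancestors. On $\mathcal G$, only skeletons with at most $n/2$ vertices occur. Reveal the offspring numbers and positions of the skeleton vertices. This determines whether all $p$ vertices contribute to $L_{R_1}(x)$. The rest of the tree is a forest of independent Galton–Watson trees, so by (2.3) the conditional probability of $|\mathcal T|=n$ is at most $C/n$.

Sum over the sets of labels and use (4.1). For $\lambda\in(0,1)$ and $x\in B(R_1/2)$,
$$\mathbb E^n\Big[\binom{L(x)}p;\mathcal G\Big]\le C\sqrt n\;\mathbb E_0\binom{L_{R_1}(x)}p\le C\sqrt n\,\Big(\frac{\kappa t}\lambda\Big)^pg(x).$$
If $L(x)\ge a\kappa t^2$, then Stirling's formula gives $\binom{L(x)}p\ge(\kappa t)^pR_1^{a-o(1)}$. Sum over $x$ and let $\lambda\to1$. The $\mathbb P^n$-expected number of such $x$ on $\mathcal G$ is at most $\sqrt n\,R_1^{2-a+o(1)}\le R_1^{4-a+o(1)}$.

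*Lower bound in case (a).* Put $R_2=R^{1/(1+\eta)}$. Call a BRW *successful* if, after translating its root to $0$, it satisfies the event of Proposition 6.1 at radius $R_2$. A forest of at least $J_0/2$ independent BRWs has no successful member with probability at most $\exp(-J_0R_2^{-2-\eta}/2)\le e^{-n^c}$. By Lemma 5.1, w.h.p. under $\mathbb P^n$ some subtree $\mathcal T_v$ is successful.

*Lower bound in cases (b) and (c).* Let $j=\lfloor R^{2-\eta}\rfloor$ and let $Z_j$ be the size of generation $j$. By a first moment bound and Hoeffding's inequality, generations $0,\dots,j$ lie in $B(R/2)$ except with probability $o(R^{-2})$.

When they do, $A_R$ requires some particle of generation $j$ to have a subtree of height at least $R^2/2$ or of spatial radius at least $R/2$. By (2.4) and (2.8),
$$\mathbb P_0(A_R,\ Z_j<R^{2-2\eta})\le Cj^{-1}R^{2-2\eta}R^{-2+o(1)}+o(R^{-2})=o(R^{-2}).$$
If $Z_j\ge R^{2-2\eta}$, apply Proposition 6.1 at radius $R^{1-2\eta}$ to the subtree of each particle of generation $j$. Each succeeds with probability at least $R^{-2+3\eta}$, so all fail with probability at most $e^{-R^\eta}$. The killed subtrees are contained in $\mathcal T^{B(R)}$, so the lower bound holds for $L_R$ as well as for $L$. ∎

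## 7. The cover time

### 7.1 Upper bound on the number of unvisited points

Suppose that $\liminf u_N\ge u>0$, and fix $\eta\in(0,u)$. We show that $U<N^{4-u+\eta}$ w.h.p. This gives part 1 of Theorem 2 and the upper bound in part 3.

Let $\mathcal E_n$ be the set of forests that have size at least $(1-2\delta)n$ and miss at least $N^{4-u+\eta}$ points of the torus. Put $\omega=(1-\delta)/(\kappa N^4\log N)$. Consider any forest of independent BRWs. By Proposition 3.3, the probability that it has size at least $(1-2\delta)n$ and misses a given point is at most $e^{-\omega(1-2\delta)n}$. So it lies in $\mathcal E_n$ with probability at most
$$\epsilon_n=N^{u-\eta-(1-\delta)(1-2\delta)u_N}.$$
For small $\delta$ we have $\epsilon_n=o(\log^{-4}n)$. Lemma 5.1 then gives, w.h.p., a subforest that misses fewer than $N^{4-u+\eta}$ points.

### 7.2 Unvisited points in one ball

Fix $u\in(0,4)$ and $b>1$. Put
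$$\rho=e^t,\qquad R=e^{bt},\qquad Y(u)=\lfloor u\kappa t^2\rho^2/\gamma\rfloor.$$
Start $Y(u)$ independent BRWs at arbitrary points of $\partial B(\rho)$ and kill them outside $B(R)$. In this subsection $L_R$, $\ell_r$ and $F$ refer to their total local time. For admissible parameters and $X\subset B(\rho/t)$, Proposition 3.2(ii) gives
$$\mathbb Ee^F\le\rho^{\,uk\varphi(1)+o(1)}.\tag{7.1}$$

**Proposition 7.1.** Let $\eta>0$ and let $t$ be large. With probability at least $\rho^{-\eta}$, at least $\rho^{4-u-\eta}$ points of $B(\rho/t)$ have $L_R=0$. The same holds with fewer than $Y(u)$ initial particles.

*Proof.* The last statement follows from the first by monotonicity.

Fix $\nu<1/\beta$. For very negative $\lambda$ we have $\varphi<0$, so the parameters are admissible. Letting $\lambda\to-\infty$ in (7.1) gives
$$\mathbb E\Big[\exp\Big(\frac\nu{\kappa t}\sum_{x\in X}\ell_r(x)\Big);\,L_R=0\text{ on }X\Big]\le\rho^{\,u\Phi(k(\nu-1/\beta))+o(1)},\tag{7.2}$$
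where $\Phi(y)=y/(1-(1-\beta)y)$. Note that $\Phi(-1/\beta)=-1$ and $\Phi'(-1/\beta)=\beta^2$.

Choose $K\ge2$ and $\delta\in(0,u)$ with $4/K+\delta<\eta$, and let $\mathcal B=\{1/K,\dots,(K-1)/K\}$. Call $x\in B(\rho/t)$ *good* if
$$L_R(x)=0\quad\text{and}\quad\ell_{\rho^\beta}(x)\ge(u-\delta)\kappa\beta^2t^2\ \text{ for all }\beta\in\mathcal B.$$
Let $Z$ be the number of good points.

*First moment.* By Zhu's estimate (1.1),
$$\mathbb P(L_R(x)=0)\ge\Big(1-\frac{(1+o(1))\gamma}{\kappa t\rho^2}\Big)^{Y(u)}=\rho^{-u+o(1)}.$$
Use (7.2) with $k=1$ and $\nu=-\varepsilon$. The probability that $L_R(x)=0$ while the condition at $\beta$ fails is at most $\rho$ to the power
$$\varepsilon(u-\delta)\beta^2+u\Phi(-\varepsilon-1/\beta)+o(1)=-u-\varepsilon\delta\beta^2+O(\varepsilon^2)+o(1).$$
For small $\varepsilon$ this is negligible. So $\mathbb EZ\ge\rho^{4-u-o(1)}$.

*Second moment.* Let $\beta\in\mathcal B$ and $t\rho^\beta\le\|x-y\|<t\rho^{\beta+1/K}$. Use (7.2) with $k=2$ and $\nu=1/(2\beta)$. It gives
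$$\mathbb P(x,y\text{ good})\le\rho^{-u-(u-\delta)\beta+o(1)}.$$
For pairs with $\|x-y\|<t\rho^{1/K}$, use $\mathbb P(L_R(x)=0)\le\rho^{-u+o(1)}$, which is (7.2) with $k=1$ and $\nu=0$. Summing over pairs,
$$\mathbb EZ^2\le\rho^{2(4-u)+4/K+\delta+o(1)}.$$
The Paley–Zygmund inequality completes the proof. ∎

### 7.3 Lower bound on the number of unvisited points

Suppose that $\limsup u_N\le u$, where $u\in(0,4)$. We may assume $n\ge N^4$. Indeed, this holds in part 3, and part 2 is trivial otherwise.

Fix $u<u_1<u_2<4$. Then fix $\delta\in(0,\frac12)$ with $u/(1-\delta)^2<u_1$, and $\eta\in(0,\delta/8)$. Put
$$\rho=e^t=N^{1-\delta},\qquad R=e^{bt}=N^{1-\delta/4},\qquad M=\lfloor N^{\delta/4}\rfloor .$$
We show that $U\ge\rho^{4-u_2-\eta}$ w.h.p. under $\mathbb P^n$. Since $u_2-u$, $\delta$ and $\eta$ can be taken arbitrarily small, this completes the proof of Theorem 2.

*Step 1: random balls.* Choose centres $c_1,\dots,c_M$ uniformly on the torus, independently of each other and of the walk. Let $E$ be the event that the balls $B(c_i,2R)$ are disjoint and avoid the starting point. It depends only on the centres, and it has probability $1-O(M^2R^4/N^4)\to1$. We work on $E$.

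A *pioneer of index $i$* is a vertex in $B(c_i,\rho)$ with no strict ancestor in $\bigcup_jB(c_j,\rho)$. Such a vertex lies in $c_i+\partial B(\rho)$. Let $Y_i$ be the number of pioneers of index $i$. Let $L^{(i)}$ be the total local time of their subtrees, killed outside $B(c_i,R)$.

Let $\mathcal F$ be generated by the centres and by the spatial tree with all strict descendants of pioneers removed. Under the *unconditioned* law $\mathbb P_0$, given $\mathcal F$, the subtrees of the pioneers are independent BRWs. So the fields $L^{(i)}$ are conditionally independent, and §7.2 applies to each of them.

To pass to $\mathbb P^n$ we use that $\mathbb P(|\mathcal T|=n)=N^{-6+o(1)}$. Any event of $\mathbb P_0$-probability $O(N^{-7})$ therefore has $\mathbb P^n$-probability $o(1)$.

*Step 2: descendants of pioneers stay in their balls.* We claim that w.h.p. under $\mathbb P^n$, no pioneer of any index $i$ has a descendant outside $B(c_i,R)$.

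Lift the walk to $\mathbb Z^4$. By Hoeffding's inequality, w.h.p. we have $\|S_v-S_{v'}\|\le\sqrt j\log n$ whenever $v'$ descends from $v$ in $j$ generations. Assume that this holds.

Put $h=R^2/(8\log^2n)$, which is at least $\rho^2$. Let $\mathcal K_h$ be the set of vertices whose subtree has height at least $h$. A pioneer with an escaping descendant has a descendant at distance at least $R/2$, so it belongs to $\mathcal K_{2h}$. Its centre then lies in the projection of the set $V=S(\mathcal K_{2h})+B(\rho)$.

For $v\in\mathcal K_{2h}$, consider the first $\lceil\rho^2\rceil$ vertices of a longest line of descent from $v$. They belong to $\mathcal K_h$ and lie within $\rho\log n$ of $S_v$. Double counting gives
$$\rho^2|V|\le|\mathcal K_h|\,|B(2\rho\log n)|.$$
By (2.6), $\mathbb E^n|\mathcal K_h|\le N^{2+\delta/2+o(1)}$. The centres are independent of $V$. So the probability that one of them lies in the projection of $V$ is at most
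$$o(1)+MN^{-4}\rho^2N^{2+\delta/2+o(1)}\le o(1)+N^{-5\delta/4+o(1)}.$$
This proves the claim.

Every vertex in $B(c_i,\rho)$ lies in the subtree of a pioneer, and the balls $B(c_j,R)$ are disjoint. Hence, w.h.p. under $\mathbb P^n$,
$$L=L^{(i)}\ \text{ on }B(c_i,\rho)\quad\text{for every }i.\tag{7.3}$$

*Step 3: many balls have few pioneers.* Put $A=21/(u_2-u_1)$. Choose $\beta<1$ so close to $1$ that
$$\frac{Au_2}{1+(1-\beta)A}-Au_1>20.$$
Call $i$ *light* if the average of $L$ over $B(c_i,\rho^\beta)$ is at most $u_1\kappa t^2$.

The mean of this average over all positions of the centre is exactly $n/N^4$, which is at most $(u/(1-\delta)^2+o(1))\kappa t^2$. By Markov's inequality, given the walk, the indices are light independently with probability bounded below. So for some $c>0$, w.h.p. under $\mathbb P^n$ at least $cM$ indices are light.

Now apply (7.1) at level $u_2$, with $k=1$, $\lambda=0$ and $\nu=-A$. Then $\varphi(1)=-A/(1+(1-\beta)A)$. Since $L\ge L^{(i)}$, on the event $E\cap\{Y_i>Y(u_2)\}$ we get
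$$\mathbb P_0(i\text{ is light}\mid\mathcal F)\le\rho^{\,Au_1+u_2\varphi(1)+o(1)}\le\rho^{-20}.$$
We have $M\rho^{-20}\le N^{-9}$. So w.h.p. under $\mathbb P^n$, every light index has $Y_i\le Y(u_2)$. Consequently the $\mathcal F$-measurable event
$$E'=E\cap\big\{\#\{i:Y_i\le Y(u_2)\}\ge cM\big\}$$
satisfies $\mathbb P^n(E')\to1$.

*Step 4: one of these balls has many unvisited points.* Say that $i$ *succeeds* if $L^{(i)}$ vanishes at $\rho^{4-u_2-\eta}$ or more points of $B(c_i,\rho)$. By Proposition 7.1 and conditional independence,
$$\mathbb P_0(E',\ \text{no index succeeds})\le(1-\rho^{-\eta})^{cM}=O(N^{-7}).$$
So w.h.p. under $\mathbb P^n$ some index succeeds. By (7.3), $U\ge\rho^{4-u_2-\eta}$ w.h.p. This proves Theorem 2. ∎
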